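# Exact controller synthesis is undecidable for stable linear systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Symbolic models solve control problems for stable linear systems up to an arbitrary precision ε. We show that no method can remove this qualification. For a fixed stable linear system with inputs in a cube and no state constraints, point-to-point reachability is undecidable. For another fixed stable, controllable system, it is undecidable whether the state can be kept in the unit cube. Both results hold in continuous and in discrete time. In discrete time with one scalar disturbance, it is undecidable whether any initial state admits a safe controller. The set of such states can also be impossible to approximate algorithmically. All dynamics are linear and all constraints are convex.

## 1. Introduction

Consider

$$x'=Ax+Bu,\qquad x\in\mathbb R^n,\quad u\in[-1,1]^m. \tag{1}$$

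Throughout, $x'$ means $\dot x(t)$ in continuous time and $x(t+1)$ in discrete time. Continuous-time inputs are measurable. We call $A$ *stable* if it is Hurwitz or Schur, respectively.

Symbolic control aims to make controller synthesis algorithmic by replacing a plant with a finite game. Pola and Tabuada [PT] obtained symbolic models for incrementally stable systems with disturbances, and constructed them explicitly for stable linear systems. They conclude that a controller exists for the plant if and only if one exists for the model, "up to the resolution ε". Later work obtained sound abstractions without stability [ZPMT] and completeness up to a robustness margin [Liu]. The underlying question remained: is exact synthesis decidable, even for (1)?

### Best previous results

**Reachability.** In discrete time the problem is decidable when the control set is an affine subspace [KL]. Fijalkow, Ouaknine, Pouly, Sousa-Pinto and Worrell [FOPSW] proved undecidability for nonconvex control sets, namely finite unions of affine subspaces. For convex polytopes they proved hardness for the Positivity Problem for linear recurrences, and decidability remained open. They also proved that reachability *from the origin* is decidable for *simple* systems. In these, $A$ is stable, a power of $A$ has real spectrum, and the control polytope has $0$ in its relative interior.

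In continuous time, Dantam and Pouly [DP] state that point-to-point reachability is open. They decide special cases, several under Schanuel's conjecture.

**Safety.** The maximal controlled invariant set has been studied since Bertsekas [Ber]. In discrete time it is exactly computable for boxes in controller canonical coordinates [VSLS, TP]. For controllable systems, Rungger and Tabuada [RT] compute invariant sets after arbitrarily small changes to the constraints, and describe exact computation as open. Villanueva and Houska [VH] recently proved it coNP-hard.

Karimov, Ouaknine and Worrell [KOW] proved it decidable whether a polyhedral transition relation has an infinite path from *some* real state. For a *given* initial state, they note the connection with hard problems in number theory.

Two recent undecidability results concern different questions: stability of the piecewise-affine closed loop produced by model predictive control [Lö], and existence of polyhedral invariants for programs with branching [Mo].

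### New results

**Theorem 1 (reachability).** *In both continuous and discrete time, there are rational matrices $A,B$, with $A$ stable and $B$ of full row rank, and a rational target $x_*$, with the following property. No algorithm decides, given a rational $x_0$, whether (1) can be steered from $x_0$ to $x_*$.*

*In discrete time, the only eigenvalue of $A$ is $1/2$. In continuous time, the result also holds when the arrival time must be a multiple of any fixed rational $\tau>0$.*

The discrete-time system is simple in the sense of [FOPSW], so their decidability theorem does not extend to arbitrary sources. The last assertion covers the sampled systems $T_\tau(\Sigma)$ of [PT].

**Theorem 2 (safety).** *In both continuous and discrete time, there is a rational controllable pair $(A,B)$, with $A$ stable, with the following property. No algorithm decides, given a rational $x_0$, whether some trajectory of (1) from $x_0$ stays in $[-1,1]^n$ forever.*

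Now add a disturbance, in discrete time:

$$x'=Ax+Bu+Gv,\qquad u\in[-1,1]^m,\quad v\in[-1,1]. \tag{2}$$

A *box* is a product of compact intervals, possibly degenerate. The *winning set* $\mathcal W(X)$ is the largest $S\subseteq X$ such that every $x\in S$ has an input $u$ giving $x'\in S$ for all $v$. It is also called the maximal robust controlled invariant set.

**Theorem 3 (disturbances).**

*(a) There is a rational system (2), with $A^2=0$, for which no algorithm decides, given a rational box $X$, whether $\mathcal W(X)$ is empty.*

*(b) There are a rational system (2), with $A^2=0$, and a rational box $X$ such that the minimum of one coordinate over $\mathcal W(X)$ is a noncomputable real number. Hence no algorithm can produce, for every rational $\varepsilon>0$, a finite union of rational polytopes within Hausdorff distance $\varepsilon$ of $\mathcal W(X)$.*

Without the disturbance, the problem in (a) is a linear program, because averaging a safe trajectory gives a safe equilibrium.

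It follows that no algorithm can turn these synthesis problems into finite games with the same answer, whatever notion of abstraction it uses. We also obtain a counterpart to [KOW].

**Corollary 4.** *There is a fixed, bounded linear constraint loop over the reals whose termination from a given rational state is undecidable.*

### Method

The obstacle is convexity. An average of admissible trajectories is admissible, so a plant that can take two branches of a computation can also take a mixture of them.

For reachability, we let the arrival time encode a candidate solution of a Diophantine equation. Moments of the input then verify integrality. In continuous time we borrow the trigonometric integer tests of Richardson [Ri] and Laczkovich [La].

For safety, we use linear programming duality. Piecewise-affine maps are known to arise as optimizers [HGL, Lö], but a safety problem has no objective to optimize. We make the state carry both a computation and a dual certificate of its optimality. Any deviation creates a duality gap that is incompatible with staying bounded.

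## 2. Preliminaries

Norms are maximum norms. Inequalities and positive parts of vectors are taken coordinatewise. Polytopes are bounded. Notation introduced in a proof is local to it.

Fix a recursively enumerable, undecidable set $K\subseteq\{1,2,\dots\}$. We use two classical facts.

* Some counter machine, started with $a$ in its first counter and zero in the others, halts exactly when $a\in K$ [Mi].
* There is an integer polynomial $Q$ such that $a\in K$ exactly when $Q(a,y)=0$ has a solution in nonnegative integers [Ma].

Following Putnam, form $y_0(1-Q(y_0,y)^2)$, and replace each variable by a sum of four squares. This gives an integer polynomial $D$ in $k$ variables such that, for integers $a\ge1$,

$$a\in K\iff a\in D(\mathbb Z^k)\iff a\in D(\mathbb N^k). \tag{3}$$

For Theorem 1 it suffices to use inputs in $[0,1]^m$ and to ignore the rank condition. To see this, add inputs $\bar u_0,\dots,\bar u_n\in[0,1]$ and add $(\bar u_1,\dots,\bar u_n)$ to $x'$. Append a state $y'=\gamma y+\sum_i\bar u_i$, where $\gamma=1/2$ in discrete time and $\gamma=-1$ in continuous time. The input matrix now has full row rank. Requiring $y$ to start and end at $0$ forces the new inputs to vanish. Finally, rescale all inputs to $[-1,1]$ and remove the resulting constant term by a rational translation of the state.

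## 3. Reachability in discrete time

### 3.1 A linear program that decodes its horizon

Put

$$E(n_0,\dots,n_k)=D(n_0-n_1^2,\ \dots,\ n_{k-1}-n_k^2),\qquad d=\max(3,\deg E).$$

For $T\ge1$, a *weight* is a function $\mu:\{1,\dots,T\}\to[0,\infty)$. Write $\mu[f(j)]=\sum_j\mu(j)f(j)$. Let $S(a,T)$ be the following linear system in unknown weights.

1. Require $\nu_0[1]=1$ and $\nu_0[j]=T$.

2. For $i=1,\dots,k$, require
$$\nu_i[1]=\mu_i[1]=1,\qquad \mu_i[j^2+(j+1)^2]=2\nu_{i-1}[j],$$
$$\psi_i\le2\nu_{i-1},\qquad \psi_i[j]=\nu_i[j^2],$$
$$\nu_i[j^4]-2\psi_i[j^2]+\mu_i[j^2(j+1)^2]=0. \tag{4}$$

3. For each monomial $n_{i_1}\cdots n_{i_l}$ of $E$, ordered so that $i_1\ge\dots\ge i_l$, take new weights $\rho_1,\dots,\rho_l$. With $Y_0=1$ and $Y_h=\rho_h[j^{d+1}]$, require
$$\rho_h\le\nu_{i_h},\qquad \rho_h[j^d]=Y_{h-1}\qquad(1\le h\le l).$$

4. Replace each monomial of $E$ by its $Y_l$, and require the result to equal $a$.

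**Lemma 5.** *If $S(a,T)$ is feasible, then $a\in K$. If $a\in K$, then for some $T\ge a$ it has a solution in which all weights are at most $2$.*

*Proof.* Take a solution. We show by induction that each $\nu_i$ is a unit mass at an integer $n_i$. Condition 1 gives this for $i=0$, with $n_0=T$.

Suppose $\nu_{i-1}$ is a unit mass at $N$. Then $\psi_i$ is supported at $N$, so

$$2\psi_i[j^2]=2N\nu_i[j^2]=\mu_i[j^2+(j+1)^2]\;\nu_i[j^2].$$

Equation (4) therefore reads

$$\sum_{n,j}\nu_i(n)\mu_i(j)\,(n^2-j^2)\bigl(n^2-(j+1)^2\bigr)=0.$$

Every term is nonnegative. Hence the support of $\nu_i$ lies in $\{j,j+1\}$ for every $j$ in the support of $\mu_i$. There are at least two such $j$, because $j^2+(j+1)^2$ is odd while its $\mu_i$-average $2N$ is even. Two distinct pairs share at most one point, so $\nu_i$ is a unit mass.

Condition 3 now gives $Y_h=n_{i_h}Y_{h-1}$. Condition 4 gives $E(n_0,\dots,n_k)=a$, so $a\in K$.

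Conversely, let $D(r)=a$. Choose $n_k>a+2+\|r\|$, and set $n_{i-1}=n_i^2+r_i$ and $T=n_0$. Then $n_0>\dots>n_k$. Let $\nu_i$ be the unit mass at $n_i$.

The number $2n_{i-1}$ lies between $2n_i^2-2n_i+1$ and $2n_i^2+2n_i+1$. So a suitable $\mu_i$ exists on $\{n_i-1,n_i\}$. Put

$$\psi_i=(n_i^2/n_{i-1})\,\nu_{i-1},\qquad \rho_h=(Y_{h-1}/n_{i_h}^d)\,\nu_{i_h}.$$

The first ratio is at most $2$. The second is at most $1$, since $Y_{h-1}$ is a product of at most $d$ factors, each at most $n_{i_h}$. All conditions hold. ∎

### 3.2 The control system

Let $w(t)$, for $0\le t<T$, list the values of all weights at $j=T-t$. Nonnegativity and the pointwise inequalities of $S(a,T)$ say that $w(t)$ lies in a fixed rational polyhedral cone $\Gamma$.

For each weight, keep a vector in $\mathbb R^{d+2}$, initially zero. At each step, add the current value of the weight to its first entry. Then apply the unipotent matrix that takes $(j^l)_{l=0}^{d+1}$ to $((j+1)^l)_{l=0}^{d+1}$. At time $T$ this vector holds the moments of the weight.

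Append three coordinates with values $(1,t,a)$ at time $t$. We obtain

$$\xi'=J\xi+B_0w,\qquad \xi(0)=\xi_a,$$

with $J$ unipotent. The equations of $S(a,T)$ say that $\xi(T)$ lies in a fixed rational subspace $V$.

The bounded solutions in Lemma 5 have $\|\xi(T)\|\le2T^{d+2}$. Fix an integer $M\ge\sup_{T\ge1}2^{1-T}T^{d+2}$. Consider

$$x'=\tfrac12(Jx+B_0w)+c,\qquad y_1'=\tfrac12y_1+\omega,\qquad y_2'=\tfrac12y_2+y_1,$$

with inputs in the cone

$$\widehat\Gamma=\{(w,c,\omega):w\in\Gamma,\ c\in V,\ \|c\|\le M\omega\}.$$

The source is $(\xi_a,0,0)$ and the target is $(0,1,0)$. As in a similar device in [FOPSW], the last two coordinates confine $\omega$ to the final step.

Suppose the target is reached at time $T$. Then $T\ge1$, and $y_2(T)=0$ forces $\omega(t)=0$ and $c(t)=0$ for $t<T-1$. Let $\xi$ be driven by $2^tw(t)\in\Gamma$. Then

$$0=x(T)=2^{-T}\xi(T)+c(T-1).$$

Thus $\xi(T)\in V$, and $a\in K$ by Lemma 5.

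Conversely, let $a\in K$, and take $T$ and $w$ from Lemma 5. Apply $2^{-t}w(t)$. Keep $\omega=0$ and $c=0$ until the last step, and there use $\omega=1$ and $c=-2^{-T}\xi(T)$. This reaches the target with inputs of norm at most $M$.

Finally, write $(w,c,\omega)=Hu$ with $u\in[0,1]^m$, where the columns of $H$ are the vertices of $\widehat\Gamma\cap\{\|\cdot\|\le M\}$. The set $H[0,1]^m$ contains that polytope and lies in $\widehat\Gamma$, so both implications remain valid. The only eigenvalue of the system is $1/2$. This proves Theorem 1 in discrete time. ∎

## 4. Reachability in continuous time

Put $\vartheta=\ln2$. We first use an open cone as the target, and then replace it by a point.

### 4.1 An open cone as target

**Lemma 6.** *There are rational matrices $A_0,B_0,R$, with the spectrum of $A_0$ on the imaginary axis, and rational vectors $\xi_a$ computable from $a$, with the following properties. For $t\in\mathbb R$ and bounded, measurable, compactly supported $w\ge0$, put*

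$$\Xi_a(t,w)=e^{A_0t}\xi_a+\int_{\mathbb R}e^{A_0s}B_0w(s)\,ds.$$

*(i) If $R\,\Xi_a(t,w)>0$ for some $t,w$, then $a\in K$.*

*(ii) Let $a\in K$ and let $\tau>0$ be rational. There are $w$ supported in $[0,\infty)$ and multiples $T_n\to\infty$ of $\tau$ such that $\Xi_a(T_n-\vartheta,w)$ converges to a vector $\xi_\infty$ with $R\xi_\infty>0$.*

*Proof.* For $g=(g_0,\dots,g_k)$, define the polynomial

$$H(a,g)=g_0^{\deg D}\bigl(D(g_1/g_0,\dots,g_k/g_0)-a\bigr).$$

By bounding its derivatives, choose a positive rational polynomial $\Lambda$ such that

$$|H(a,\hat g)-H(a,g)|\le\Lambda(a,g)\|\hat g-g\|\quad\text{whenever }\|\hat g-g\|\le4.$$

Consider the following conditions on real parameters $g,\delta,\eta$, on $\alpha>0$, and on functions $w_0,\dots,w_k\ge0$. They are imposed for every $i$:

$$6<g_0<7,\quad 0<\delta<1,\quad 0<4\eta(1+g_i^2)<\delta^2,\quad |H(a,g)|+4\delta\Lambda(a,g)<1, \tag{5}$$

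$$\Bigl|\int w_i-\alpha\Bigr|<\alpha\eta,\quad
\Bigl|\int s\,w_i-\alpha g_i\Bigr|<\alpha\eta,\quad
\Bigl|\int(s^2+1-\cos s)w_i-\alpha g_i^2\Bigr|<\alpha\eta. \tag{6}$$

*These conditions are satisfiable exactly when $a\in K$.* If they hold, then $\eta<1/4$, and

$$\int\bigl((s-g_i)^2+1-\cos s\bigr)w_i<\alpha\eta(1+|g_i|)^2<\tfrac12\alpha\delta^2<\delta^2\int w_i.$$

So some $s$ satisfies $(s-g_i)^2+1-\cos s<\delta^2$. Since $1-\cos s\ge2\pi^{-2}\operatorname{dist}(s,2\pi\mathbb Z)^2$, the number $g_i$ is within $4\delta$ of some $\hat g_i\in2\pi\mathbb Z$. Necessarily $\hat g_0=2\pi$. Write $\hat g=2\pi(1,r)$. Then

$$(2\pi)^{\deg D}\,|D(r)-a|=|H(a,\hat g)|<1,$$

so $D(r)=a$.

Conversely, if $D(r)=a$ with $r\in\mathbb N^k$, take $g=2\pi(1,r)$. Choose $\delta$ and then $\eta$ small enough for (5). For any $\alpha>0$, condition (6) holds when $w_i$ is $\alpha$ times the uniform density on a sufficiently short interval starting at $g_i$.

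*Generating the parameters.* Take distinct primes $p_1,\dots,p_{k+3}$, and put

$$C_l(t)=\cos(\sqrt{p_l}\,t),\qquad S_l(t)=\sin(\sqrt{p_l}\,t)/\sqrt{p_l}.$$

Then $\dot C_l=-p_lS_l$ and $\dot S_l=C_l$. Let the $k+3$ parameters $g,\delta,\eta$ be the ratios $S_l/C_l$, and let $\alpha=\prod_lC_l^{2\nu}$ for a large fixed integer $\nu$. Multiply (5) by $\alpha$, and include the inequality $\alpha>0$.

Conditions (5) and (6) now become finitely many strict homogeneous linear inequalities, with rational coefficients, in two kinds of quantities:

* monomials of bounded degree in $a$ and the $C_l,S_l$;
* the integrals $\int(1,s,s^2,\cos s,\sin s)\,w_i(s)\,ds$.

The vector of all those monomials solves a rational linear differential equation in $t$. The equation has imaginary spectrum, and its initial value is rational and computable from $a$. The vector $(1,s,s^2,\cos s,\sin s)$ solves such an equation in $s$. Taking direct sums defines $A_0,B_0,\xi_a$, and the inequalities define $R$. This proves (i).

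The numbers $2\pi,\tau\sqrt{p_1},\dots,\tau\sqrt{p_{k+3}}$ are linearly independent over $\mathbb Q$. By Kronecker's theorem, every tail of the sequence $(\sqrt{p_l}(n\tau-\vartheta))_l$ is dense modulo $2\pi$. Choose a subsequence along which the $C_l$ have nonzero limits and the ratios tend to the parameters chosen above. Choose $w$ for the limiting value of $\alpha$. This proves (ii). ∎

### 4.2 A point as target

We add inputs that are almost forced to switch on at time $\vartheta$ before arrival. Small shifts of these switching times can cancel the remaining state.

Let $x=(\xi,\sigma,\kappa)$, where $\sigma$ has one entry for each row of $R$ and $\kappa$ is scalar. Put

$$\widehat A=\operatorname{diag}(A_0-2I,\,-2I,\,-3),\qquad Qx=R\xi-\sigma-\kappa\mathbf 1.$$

Let $b_1,\dots,b_N$ be a rational basis of $\ker Q$, and let $b_0=-\sum_{i\ge1}b_i$. The function

$$\varphi(s)=e^{-s}-4e^{-3s}$$

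is negative before $\vartheta$, positive after $\vartheta$, and has a simple zero there. Each smooth function $Qe^{\widehat A(s-\vartheta)}b_i$ vanishes at $\vartheta$ and is $O(e^{-s})$ as $s\to\infty$. Hence there is a constant $C$ with

$$\|Qe^{\widehat A(s-\vartheta)}b_i\|\le C|\varphi(s)|\qquad(s\ge0,\ 0\le i\le N). \tag{7}$$

Fix a rational $M>C$. With all inputs in $[0,1]$, consider the stable system

$$\dot x=\widehat Ax+(B_0w,\tilde w,0)+\sum_{i=0}^Nb_iv_i,\qquad
\dot y_1=-y_1+\sum_{i=0}^N v_i,\qquad \dot y_2=-3y_2+\sum_{i=0}^N v_i.$$

The source is $x=(\xi_a,0,M/8)$, $y=(0,1/4)$. The target is $x=0$, $y=y^*:=(N+1)(1/2,\,7/24)$.

Fix a horizon $T$, put $t=T-\vartheta$, and extend all inputs by zero outside $[0,T]$. For $s\ge0$, let

$$d_i(s)=v_i(T-s)-\mathbf 1_{[0,\vartheta]}(s).$$

Then $\varphi d_i\ge0$. Variation of constants and $\sum_i b_i=0$ give

$$\begin{aligned}
Z_0&:=e^{-\widehat A\vartheta}x(T)=\tilde x+\sum_i\int_0^\infty e^{\widehat A(s-\vartheta)}b_i\,d_i(s)\,ds,\\
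Z_1&:=y_1(T)-y_1^*=\sum_i\int_0^\infty e^{-s}d_i(s)\,ds,\\
Z_2&:=Z_1-4\bigl(y_2(T)-y_2^*\bigr)=\sum_i\int_0^\infty\varphi(s)d_i(s)\,ds-e^{-3T}.
\end{aligned}$$

Here

$$\tilde x=\bigl(e^{-2t}\,\Xi_a(t,\bar w),\ \tilde\sigma,\ Me^{-3T}\bigr),\qquad \bar w(s)=e^{2(t-s)}w(t-s),$$

and $\tilde\sigma\ge0$ is the contribution of $\tilde w$. The target is reached exactly when $(Z_0,Z_1,Z_2)=0$.

**Reaching the target implies $a\in K$.** From $Z_2=0$ we get $\sum_i\int|\varphi d_i|=e^{-3T}$. Then $Z_0=0$ and (7) give $\|Q\tilde x\|\le Ce^{-3T}$. Therefore

$$e^{-2t}R\,\Xi_a(t,\bar w)=Q\tilde x+\tilde\sigma+Me^{-3T}\mathbf 1>0.$$

Lemma 6(i) gives $a\in K$.

**If $a\in K$, the target is reached at a multiple of $\tau$.** Take $T_n$ and $\xi_\infty$ from Lemma 6(ii), and put $t_n=T_n-\vartheta$. Let $\mathcal R_n$ be the set of attainable values of

$$\bigl(e^{2t_n}Z_0,\ e^{2t_n}Z_1,\ e^{3T_n}Z_2\bigr)$$

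at horizon $T_n$. This set is convex. Fix any $\sigma\ge0$, $m\in\mathbb R^{N+1}$ and $\gamma\ge0$, and choose the inputs as follows.

* Choose $w$ so that $\bar w$ is the function supplied by Lemma 6(ii).
* Choose $\tilde w$ constant, so that $e^{2t_n}\tilde\sigma=\sigma$.
* Let $v_i(T_n-s)$ be the indicator of $0\le s\le\vartheta+m_ie^{-2t_n}$.
* Add to $v_0(T_n-s)$ the constant $\gamma e^{-3T_n}/\int_1^2\varphi$ on $1\le s\le2$.

The inputs $w,\tilde w$ are $O(e^{-2t_n})$, so all inputs are admissible for large $n$. Since $\varphi(\vartheta)=0$, the shifted switches contribute only $O(e^{-4t_n})$ to $Z_2$. The resulting points of $\mathcal R_n$ therefore converge to

$$\Bigl((\xi_\infty,\sigma,0)+\sum_i m_ib_i,\quad \tfrac12\sum_i m_i,\quad \gamma-1\Bigr).$$

The map $m\mapsto(\sum m_ib_i,\sum m_i)$ is onto $\ker Q\times\mathbb R$. So these limits fill the set

$$\{(x,z_1,z_2):Qx\le R\xi_\infty,\ z_2\ge-1\},$$

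which is a neighbourhood of $0$. Choose a simplex in this set with $0$ in its interior. For large $n$, the set $\mathcal R_n$ contains points so close to the vertices that their convex hull contains $0$. By convexity, $0\in\mathcal R_n$.

This completes the proof of Theorem 1. ∎

## 5. Safety

We treat both time models together. Let $P\subseteq\mathbb R^d\times\mathbb R^d$ be a polytope. A *$P$-path* is an infinite sequence, or a Lipschitz curve on $[0,\infty)$, satisfying $(\zeta,\zeta')\in P$. In continuous time, such conditions are understood almost everywhere.

We may define $P$ using bounded auxiliary variables, since projections of rational polytopes are rational polytopes. Along a path these variables can be chosen measurably, for example as the lexicographically least feasible values.

A *circuit* is a map $F(x)=Cz$, where

$$z=(Wx+Lz+b)_+,$$

all data are rational, and $L$ is strictly lower triangular. Every map built from rational affine maps and positive parts has this form.

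### 5.1 Convex constraints can force nonlinear dynamics

**Lemma 7.** *Let $F:\mathbb R^d\to\mathbb R^d$ be a circuit and $X$ a rational polytope. There is a rational polytope $P$ of transitions on $(x,\lambda,g)\in\mathbb R^d\times\mathbb R^d\times\mathbb R$ such that:*

*(a) Every $P$-path with $g(0)=\lambda(0)\cdot x(0)$ satisfies $x'=F(x)$ and $x\in X$.*

*(b) Every solution of $x'=F(x)$ that stays in $X$ extends to a $P$-path with $\|\lambda\|\le1$ and $g=\lambda\cdot x$.*

*Proof. Constants.* Working backwards through the indices, choose positive rationals

$$c_i>6\sum_{j>i}|L_{ji}|c_j.$$

Scale $c$ down so that $\|W^\top q\|\le1$ whenever $0\le q\le2c$. Choose a rational $\epsilon\in(0,1)$ such that $|\epsilon C^\top\ell|\le c/3$ whenever $\|\ell\|\le1$. For such $q$ and $\ell$,

$$h(q,\ell):=c+L^\top q+\epsilon C^\top\ell\quad\text{satisfies}\quad c/3\le h(q,\ell)\le 5c/3. \tag{8}$$

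Let $\Delta$ be a diagonal $0/1$ matrix. The equation $q=\Delta h(q,\ell)$ has the unique solution

$$q_\Delta(\ell)=(I-\Delta L^\top)^{-1}\Delta(c+\epsilon C^\top\ell).$$

Back substitution shows that $0\le q_\Delta(\ell)\le2c$ for $\|\ell\|\le1$. Decrease $\epsilon$ until all the finitely many maps $W^\top q_\Delta$ are $\frac12$-Lipschitz. Let the rational number $M$ bound both $\sum_i|x_i|$ and the circuit values $z$ for $x\in X$.

*The polytope.* With auxiliary variables $z,\sigma,p,q,\ell$, impose

$$x\in X,\quad \|\lambda\|,\|\ell\|\le1,\quad |g|\le M,\quad 0\le z\le M\mathbf 1,\quad 0\le p,q\le2c,$$

$$\sigma=z-Wx-Lz-b\ge0,\qquad p+q=h(q,\ell),$$

$$x'=Cz,\qquad g-\epsilon g'=c\cdot z-b\cdot q.$$

Also impose

$$\begin{cases}\ell=\lambda',\quad \lambda=W^\top q&\text{in discrete time},\\ \ell=\lambda,\quad \lambda-\epsilon\lambda'=W^\top q&\text{in continuous time}.\end{cases}$$

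All these constraints are linear, and they bound every variable.

Put $E=g-\lambda\cdot x$. In either time model, substitution gives

$$E-\epsilon E'=c\cdot z-b\cdot q-q\cdot Wx+\epsilon\,\ell\cdot Cz=p\cdot z+q\cdot\sigma. \tag{9}$$

*Proof of (a).* Since $E$ is bounded, (9) gives, respectively,

$$E(0)=\sum_{t\ge0}\epsilon^t(p\cdot z+q\cdot\sigma)(t),\qquad
E(0)=\frac1\epsilon\int_0^\infty e^{-t/\epsilon}(p\cdot z+q\cdot\sigma)(t)\,dt.$$

All terms are nonnegative and $E(0)=0$. Hence $p_iz_i=q_i\sigma_i=0$ for every $i$. By (8), $p_i+q_i>0$, so $\min(z_i,\sigma_i)=0$. This says that $z=(Wx+Lz+b)_+$, and therefore $x'=F(x)$.

*Proof of (b).* Let $z(t)$ be the circuit values at $x(t)$. Let $\Delta(t)$ select the indices with $z_i(t)>0$. Solve, respectively,

$$\lambda(t)=W^\top q_{\Delta(t)}(\lambda(t+1)),\qquad
\lambda(t)=\frac1\epsilon\int_t^\infty e^{-(s-t)/\epsilon}\,W^\top q_{\Delta(s)}(\lambda(s))\,ds.$$

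The right side is a contraction of the unit ball of bounded sequences, or of bounded continuous functions. So a solution exists, and in continuous time it is Lipschitz.

Set $q=q_\Delta(\ell)$, $p=(I-\Delta)h(q,\ell)$ and $g=\lambda\cdot x$. Then $p\cdot z=q\cdot\sigma=0$ and $E=0$. The calculation in (9), read backwards, gives the equation for $g$. The other constraints hold by construction. ∎

### 5.2 Starting from a known rational point

The certificate $\lambda(0)$ depends on the entire future, so we cannot supply it as data. We let the controller choose it first, and then load the input $a$. Write $\mathbf e_1$ for the first coordinate vector.

**Lemma 8.** *For $F$ and $X$ as above, there are a rational polytope $\widehat P$ and a bounded computable sequence of rational points $\zeta_a$ with the following property. A $\widehat P$-path starts at $\zeta_a$ if and only if the solution of*

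$$x'=F(x),\qquad x(0)=(1-2^{-a})\mathbf e_1 \tag{10}$$

*stays in $X$. On every such path, the $x$-coordinates first stay in the segment $[0,\mathbf e_1]$ and then follow this solution.*

*Proof.* Let $\vartheta=1$ in discrete time and $\vartheta=\ln2$ in continuous time. A *timer* has a state $y\in[0,1]^2$ and an auxiliary variable $\beta\in[0,1]$. For $j=1,2$, its equations are, respectively,

$$y_j'=2^jy_j-(2^j-1)\beta,\qquad y_j'=j(y_j-\beta).$$

Boundedness forces $y_j(0)$ to be the weighted average of $\beta$ with weights proportional to $2^{-jt/\vartheta}$.

Start at $y_j(0)=1-2^{-jm}$. The signal $\beta^*=\mathbf 1_{[0,m\vartheta)}$ is feasible. For any feasible $\beta$, the difference $\beta-\beta^*$ is orthogonal to $2^{-t/\vartheta}(\gamma-2^{-t/\vartheta})$ for every $\gamma$. Choose $\gamma$ so that this function is negative where $\beta^*=1$ and positive where $\beta^*=0$. Its product with $\beta-\beta^*$ is then nonnegative, so $\beta=\beta^*$.

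Use two timers, with $m=1$ and $m=a+1$. Their signals $(\beta_1,\beta_2)$ equal $(1,1)$ for time $\vartheta$, then $(0,1)$ for time $a\vartheta$, and then $(0,0)$ forever. Attach a polytope to each of these values.

* $P_{11}$ requires $x=x'=0$, $g=g'=0$, $\|\lambda\|\le1$ and $\|\lambda'\|\le2$.
* $P_{01}$ requires $\|(x,\lambda,g)\|\le1$ and keeps $\lambda$ constant. In discrete time it sets $x'=(x+\mathbf e_1)/2$ and $g'=(g+\lambda_1)/2$. In continuous time it sets $x'=\mathbf e_1-x$ and $g'=\lambda_1-g$.
* $P_{00}$ is the polytope of Lemma 7.

Define $\widehat P$ by the timer constraints and one further requirement: the transition of $(x,\lambda,g)$, paired with $\beta=(\beta_1,\beta_2)$, lies in the convex hull of the three sets $P_\beta\times\{\beta\}$. The three values of $\beta$ are the vertices of a triangle. So the fibre above each of them is exactly $P_\beta$.

Let $\zeta_a$ consist of $(x,\lambda,g)=0$ and the initial timer states. The first phase can move $\lambda$ to any point of the unit ball. The second ends with $x=(1-2^{-a})\mathbf e_1$ and $g=\lambda\cdot x$. Lemma 7 applies from then on. ∎

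### 5.3 Counter machines

The next lemma uses standard ideas: piecewise-affine simulation [KCG], a history register [Ben], and clocked transfers between registers [Br].

**Lemma 9.** *In each time model there are a circuit $F$ and a rational box $X$ such that the solution of (10) stays in $X$ exactly when $a\notin K$.*

*Proof.* Take the counter machine for $K$, with states $0,\dots,N$, initial state $0$ and halting state $N$. Encode a counter value $n$ by $y=1-2^{-n}$, and state $i$ by a coordinate $i/N$. The initial configuration is $(1-2^{-a})\mathbf e_1$.

Increment is $y\mapsto(1+y)/2$, and decrement is $y\mapsto2y-1$. A zero test distinguishes $y=0$ from $y\in[\frac12,1]$. Thus a machine step is given by injective, coordinatewise affine maps $F_i:Q_i\to[0,1]^d$ on finitely many disjoint rational boxes.

Let $\operatorname{clip}(s)=s_+-(s-1)_+$. The $\ell^1$-distance to a rational box is a circuit. For a large integer $M$, the circuit

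$$F(x)=\operatorname{clip}\Bigl(\sum_i\bigl(\operatorname{clip}F_i(x)-M\operatorname{dist}_1(x,Q_i)\mathbf 1\bigr)_+\Bigr) \tag{11}$$

agrees with $F_i$ on $Q_i$. Let $X$ be the part of $[0,1]^d$ where the state coordinate is at most $1-1/N$. This proves the discrete case.

For continuous time, add a history coordinate $h\in[0,1]$, initially zero. Number the boxes $0,\dots,I-1$, and on box $i$ update $h\mapsto(h+2i)/(2I)$. The images of the boxes are now disjoint boxes. Formula (11) gives circuits $F$ and $G$, with values in the unit cube, such that $G(F(x))=x$ on every source box.

Introduce a clock

$$\dot s=r,\qquad \dot r=(-s)_+-(s-8)_+,\qquad (s,r)(0)=(0,1).$$

It is periodic and stays in $[-1,9]\times[-1,1]$. It crosses $0\le s\le8$ alternately with $r=1$ and $r=-1$. For $j=0,1,2,3$, put

$$\Pi_j(v)=\operatorname{clip}\bigl(s-2j-1+(v+r-1)_+\bigr)-\operatorname{clip}(s-2j-1).$$

For $v\in[0,1]$ this is nonnegative, and along the clock it vanishes unless $r=1$ and $2j<s<2j+2$. If $v$ is constant on that interval, the time integral of $\Pi_j(v)$ over it is exactly $v$.

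Apply $\Pi_j$ coordinatewise, add a register $\bar x$ starting at zero, and set

$$\dot{\bar x}=\Pi_0(F(x))-\Pi_3(x),\qquad \dot x=-\Pi_1(G(\bar x))+\Pi_2(\bar x).$$

Each forward crossing performs

$$(x,0)\to(x,F(x))\to(0,F(x))\to(F(x),F(x))\to(F(x),0).$$

Every coordinate is monotone during each transfer, so both registers stay in the unit cube. The vector field is a circuit and hence Lipschitz, so this is its unique solution. The bound $1-1/N$ on the state coordinate of $x$ is violated exactly when the machine halts. Using $r-1$ as a coordinate puts the initial state in the form (10). ∎

By Lemmas 8 and 9, there is a fixed polytope $\widehat P$ such that

$$\text{a $\widehat P$-path starts at }\zeta_a\iff a\notin K. \tag{12}$$

The discrete case is Corollary 4.

### 5.4 Proof of Theorem 2

It remains to convert (12) into a stable, controllable system constrained by cubes. Rescale $\zeta$ so that $\widehat P$ lies in the unit cube, and list its vertices as $(\alpha_i,\beta_i)$. Put $\chi=0$ in discrete time and $\chi=1$ in continuous time. For inputs $w_i\in[0,1]$, define the residual

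$$\rho=\Bigl(\zeta-\sum_iw_i\alpha_i,\ \ 1-\sum_iw_i\Bigr).$$

Consider

$$\zeta'=-\chi\zeta+\sum_iw_i(\beta_i+\chi\alpha_i),\qquad
z_\pm'=-\chi z_\pm+\mathbf 1\pm\rho,\qquad z_\pm(0)=\mathbf 1.$$

We always have $z_++z_-=2\cdot\mathbf 1$. Both blocks therefore stay in the unit cube exactly when $\rho\equiv0$. In that case $(\zeta,\zeta')=\sum_i w_i(\alpha_i,\beta_i)\in\widehat P$. Conversely, every $\widehat P$-path has such weights. So the safe trajectories project exactly onto the $\widehat P$-paths.

After the substitution $w_i=(1+u_i)/2$, the system has the form

$$x'=A_1x+B_1u+f,\qquad x\in\mathbb R^n,$$

and $-\chi$ is the only eigenvalue of $A_1$. Write $f=f_0+\dots+f_n$, where $f_1,\dots,f_n$ is the standard basis. Replace $f$ by $\sum_jf_j\bar u_j$, with new inputs $\bar u_j\in[-1,1]$. The system is now linear and controllable.

We force each new input $\bar u$ to equal $1$. Give it two states $h,k\in[-1,1]$, both starting at $1$.

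*In discrete time,* use

$$h'=\tfrac12(h+\bar u),\qquad k'=\tfrac12k+h-\tfrac12\bar u.$$

At $h=k=1$, the constraint $k'\le1$ forces $\bar u=1$, and both states remain $1$.

*In continuous time,* use

$$\dot h=2(\bar u-h),\qquad \dot k=-2k+4h-2\bar u.$$

On a safe trajectory, $S=h+k-2$ satisfies $S\le0$, $S(0)=0$ and

$$\dot S=2S+4(1-k)\ge2S.$$

Hence $S\equiv0$. So $h=k=1$ and $\bar u=1$. This choice is indeed safe.

Each two-dimensional block is controllable from its own input. Its only eigenvalue, $1/2$ or $-2$, differs from $-\chi$. By the Hautus test the whole system is controllable. It is also stable. Its initial state is computable from $a$, and by (12) it can be kept in the cube exactly when $a\notin K$. ∎

## 6. Disturbances: proof of Theorem 3

We give the disturbance the power to restart the computation.

Let $Z$ and $\Theta$ be rational boxes, and write $\eta=(\zeta,\theta)$. Let $P_0\subseteq(Z\times\Theta)^2$ be a rational polytope of transitions that preserve $\theta$. Let $\phi:\Theta\to Z$ be rational and affine. Let $P_1$ be the polytope of all resets $(\zeta,\theta)\to(\phi(\theta),\theta)$ from $Z\times\Theta$.

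List the vertices of both polytopes as $(\alpha_i,\beta_i)$, with a label $\gamma_i\in\{0,1\}$ recording which polytope they come from. For controls $w_i\in[0,1]$ and a disturbance $v\in[0,1]$, consider

$$\eta'=\sum_iw_i\beta_i,\qquad b'=v,\qquad
\rho'=\Bigl(\eta-\sum_iw_i\alpha_i,\ \ b-\sum_iw_i\gamma_i,\ \ 1-\sum_iw_i\Bigr).$$

The state is $(\eta,b,\rho)$, and the state matrix has square zero. Rescaling the inputs and translating the state gives the form (2). For a box $\Theta_0\subseteq\Theta$, put

$$X=Z\times\Theta_0\times[0,1]\times\{0\}.$$

**Lemma 10.** *The projection of $\mathcal W(X)$ onto $\theta$ is*

$$\{\theta\in\Theta_0:\text{ a $P_0$-path starts at }(\phi(\theta),\theta)\}.$$

*Proof.* Keeping $\rho=0$ forces the $w_i$ to be convex weights representing $(\eta,b)$. So $\theta$ is preserved, and $(\eta,\eta')\in P_b$ whenever $b\in\{0,1\}$. From a winning state, let the disturbance play $1,0,0,\dots$. Then $\eta(2)=(\phi(\theta),\theta)$, and a $P_0$-path follows.

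Conversely, fix $\theta$ in the displayed set. Let $S$ be the set of points $(\zeta,\theta)$ at which a $P_0$-path starts. It is convex and contains $\eta_1=(\phi(\theta),\theta)$. Every $\eta\in S$ has a $P_0$-successor $\eta_0\in S$.

At the state $(\eta,b,0)$, mix the weights representing $(\eta,\eta_0)\in P_0$ and $(\eta,\eta_1)\in P_1$ in proportions $1-b$ and $b$. This gives $\rho'=0$ and $\eta'=(1-b)\eta_0+b\eta_1\in S$. Hence $S\times[0,1]\times\{0\}\subseteq\mathcal W(X)$. ∎

*Proof of (a).* Take $\widehat P$ from (12). Let $Z=\Theta$ be a rational box containing both projections of $\widehat P$ and all the $\zeta_a$. Let $P_0$ be $\widehat P$ with a constant parameter $\theta$ appended, and let $\phi$ be the identity. For $\Theta_0=\{\zeta_a\}$, Lemma 10 gives

$$\mathcal W(X)=\varnothing\iff a\in K.$$

Only the box $X$ depends on $a$. ∎

*Proof of (b).* Take a counter machine that runs forever and enumerates $K$ without repetition. Let it announce each element $n$ by a special instruction while a designated counter holds $n$. That counter is encoded by $y=1-2^{-n}$.

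Add a coordinate $\omega\in[0,1]$, initially zero, which this instruction updates by $\omega\mapsto\omega+1-y$. Formula (11) again gives a circuit that follows the run. Along the run, $\omega$ increases to

$$\Omega=\sum_{n\in K}2^{-n}.$$

This is a noncomputable real, as in Specker's construction [Sp]: it is irrational, and its binary digits decide $K$.

Apply Lemma 8 to this circuit and the unit cube. Form $P_0$ by appending a constant parameter $\theta\in[0,1]$ and the constraint $\omega\le\theta$. Take $Z$ large enough, $\Theta_0=\Theta=[0,1]$, and $\phi\equiv\zeta_1$. By Lemma 8, a $P_0$-path starts at $(\zeta_1,\theta)$ exactly when $\theta\ge\Omega$. By Lemma 10, the winning set projects onto $[\Omega,1]$.

Hausdorff approximations of the winning set to arbitrary precision would compute $\Omega$, which is impossible. ∎

## 7. Scope

Theorems 1 and 2 concern exact specifications. They are consistent with the approximate guarantees of [PT, Liu, RT], and show that some such relaxation is necessary. Theorem 3(b) also limits approximation. The standard outer approximations converge to the winning set [Ber, RT], but for one fixed linear system they have no computable rate of convergence.

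Our systems have large dimension and many inputs, and we have not tried to minimize either. Theorem 1 uses a source other than the origin. The special case of reachability from the origin with a centred input cube and arbitrary spectrum, on which [DP] concentrates, is not settled here.

## References

[Ben] C. H. Bennett, Logical reversibility of computation, *IBM J. Res. Develop.* 17 (1973).

[Ber] D. P. Bertsekas, Infinite time reachability of state-space regions by using feedback control, *IEEE Trans. Automat. Control* 17 (1972).

[Br] M. S. Branicky, Universal computation and other capabilities of hybrid and continuous dynamical systems, *Theoret. Comput. Sci.* 138 (1995).

[DP] M. Dantam, A. Pouly, On the decidability of reachability in continuous time linear time-invariant systems, HSCC 2021; arXiv:2006.09132.

[FOPSW] N. Fijalkow, J. Ouaknine, A. Pouly, J. Sousa-Pinto, J. Worrell, On the decidability of reachability in linear time-invariant systems, HSCC 2019; arXiv:1802.06575.

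[HGL] A. Hempel, P. Goulart, J. Lygeros, Inverse parametric optimization with an application to hybrid system control, *IEEE Trans. Automat. Control* 60 (2015).

[KCG] P. Koiran, M. Cosnard, M. Garzon, Computability with low-dimensional dynamical systems, *Theoret. Comput. Sci.* 132 (1994).

[KL] R. Kannan, R. Lipton, Polynomial-time algorithm for the orbit problem, *J. ACM* 33 (1986).

[KOW] T. Karimov, J. Ouaknine, J. Worrell, Termination is decidable for linear constraint loops over the reals, arXiv:2612.11770.

[La] M. Laczkovich, The removal of π from some undecidable problems involving elementary functions, *Proc. Amer. Math. Soc.* 131 (2003).

[Liu] J. Liu, Robust abstractions for control synthesis: completeness via robustness for linear-time properties, HSCC 2017.

[Lö] J. Löfberg, The global asymptotic stability problem for linear MPC is undecidable, arXiv:2609.09930.

[Ma] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.

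[Mi] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.

[Mo] D. Monniaux, The existence of polyhedral invariants is undecidable for linear systems, arXiv:2609.31146.

[PT] G. Pola, P. Tabuada, Symbolic models for nonlinear control systems: alternating approximate bisimulations, arXiv:0707.4205.

[Ri] D. Richardson, Some undecidable problems involving elementary functions of a real variable, *J. Symbolic Logic* 33 (1968).

[RT] M. Rungger, P. Tabuada, Computing robust controlled invariant sets of linear systems, arXiv:1601.00416.

[Sp] E. Specker, Nicht konstruktiv beweisbare Sätze der Analysis, *J. Symbolic Logic* 14 (1949).

[TP] P. Tabuada, G. Pappas, Linear time logic control of discrete-time linear systems, *IEEE Trans. Automat. Control* 51 (2006).

[VH] M. E. Villanueva, B. Houska, Verifying control invariance of H-polytopes is coNP-complete, arXiv:2610.36773.

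[VSLS] R. Vidal, S. Schaffert, J. Lygeros, S. Sastry, Controlled invariance of discrete time systems, HSCC 2000.

[ZPMT] M. Zamani, G. Pola, M. Mazo, P. Tabuada, Symbolic models for nonlinear control systems without stability assumptions, *IEEE Trans. Automat. Control* 57 (2012).
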